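\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\phic}{\phi^\circ}
\newcommand{\cc}{\mathsf c}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sd}{sd}

\title{Volume-Preserving Anisotropic Mean Curvature Flow in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every dimension $N\ge3$ the volume-preserving anisotropic flat flow of an arbitrary bounded set of finite perimeter converges to a disjoint union of Wulff shapes of equal volume. The convergence is exponential if no two of the limiting shapes touch. In general the rate is $e^{-c\sqrt t}$ for $N=3$ and $t^{-1/(N-3)}$ for $N\ge4$, and we construct smooth isotropic flows that attain these rates. In particular, the unconditional exponential convergence known in the plane fails in $\R^3$. The main tool is a quantitative Alexandrov theorem with optimal modulus which allows tangent Wulff shapes.
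\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behavior as $t\to\infty$ of sets $E_t\subset\R^N$ moving by
\begin{equation}\label{flow}
V_t=\psi^\circ(\nu_{E_t})(-\kappa^\phi_{E_t}+\lambda_t)\qquad\text{on }\partial E_t .
\end{equation}
The norms $\phi$ and $\psi^\circ$ are the surface tension and the mobility, and $\lambda_t$ keeps the volume fixed. The curvature $\kappa^\phi$ is the first variation of $P_\phi(E)=\int_{\partial^*E}\phi(\nu_E)\,d\cH^{N-1}$. Since singularities may form, we work with flat flows, whose definition is recalled in Section~\ref{ssflat}. The expected limits are unions of equal Wulff shapes $W(x,r)=\{y:\phic(y-x)<r\}$.

\subsection{Long-time behavior of the evolution}
In the plane, exponential convergence for arbitrary initial data was proved by Julin, Morini, Ponsiglione and Spadaro \cite{JMPS} for the isotropic flow, and by Kim and Kwon \cite{KK} for smooth elliptic $\phi$. Kim \cite{Ki} treats planar crystalline $\phi$. Kim and Kwon ask whether exponential convergence holds for $N=3$.

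For the isotropic flow in $\R^3$, Julin and Niinikoski \cite{JN1} proved convergence up to time-dependent translations of the balls. Julin, Morini, Oronzio and Spadaro \cite{JMOS} obtained exponential convergence under the assumption that the balls stay a positive distance apart; see also \cite{AJJ}. In higher dimensions, the scheme with a fixed time step is treated in \cite{MPS}. To our knowledge, convergence of the flat flow for general data was open in every dimension $N\ge3$, even for the Euclidean perimeter.

As in \cite{KK}, let $\mathcal M^{2,1}(\R^N)$ be the class of norms that are $C^{2,1}$ away from the origin, with $D^2\phi(\nu)$ positive definite on $\nu^\perp$.

\begin{theorem}\label{main}
Let $N\ge3$, let $\phi\in\mathcal M^{2,1}(\R^N)$, and let $\psi$ be any norm. Let $E(t)$ be a volume-preserving flat $(\phi,\psi)$-flow starting from a bounded set of finite perimeter $E_0$ with $|E_0|>0$. Then there are a disjoint union $E_\infty=\bigcup_{i=1}^dW(x_i,r)$ with $|E_\infty|=|E_0|$ and constants $C,c>0$ such that, for all $t\ge0$,
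\begin{gather}
|E(t)\Delta E_\infty|\le C\cR(t),\label{main1}\\
\sup_{E(t)\Delta E_\infty}\dist(\cdot,\partial E_\infty)+|P_\phi(E(t))-P_\phi(E_\infty)|\le C\cR(t)^{1/(2N+2)}.\label{main2}
\end{gather}
Here
\[
\cR(t)=e^{-c\sqrt t}\quad\text{if }N=3,\qquad \cR(t)=(1+t)^{-1/(N-3)}\quad\text{if }N\ge4 .
\]
If the shapes $W(x_i,r)$ have disjoint closures, in particular if $d=1$, one may take $\cR(t)=e^{-ct}$.
\end{theorem}

The rates in \eqref{main1} are optimal. Thus the question of \cite{KK} has a negative answer, and the separation hypothesis of \cite{JMOS} cannot be dropped.

\begin{theorem}\label{sharp}
Let $N\ge3$ and $\phi=\psi=|\cdot|$. There is a smooth bounded set whose flat flow is unique, is smooth for all time, converges to a union $E_\infty$ of two tangent balls, and satisfies
\[
|E(t)\Delta E_\infty|\ge ce^{-C\sqrt t}\quad(N=3),\qquad |E(t)\Delta E_\infty|\ge c(1+t)^{-1/(N-3)}\quad(N\ge4).
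\]
\end{theorem}

In this example the balls are slowly pulled together by an unstable catenoidal neck. We do not claim that the exponent in \eqref{main2} is optimal when $N\ge4$, and we do not treat crystalline $\phi$.

Theorem~\ref{main} rests on a geometric inequality for admissible sets (Definition~\ref{adm}), a class that contains all bounded $C^2$ sets. For $y\in E$ let $\pi(y)$ be a $\phic$-nearest point of $\partial E$. Define
\begin{gather*}
\lambda_E=\frac{(N-1)P_\phi(E)}{N|E|},\qquad
\delta(E)=\|\kappa^\phi_E-\lambda_E\|_{L^1(\partial E)}+|\{y\in E:\kappa^\phi_E(\pi(y))<0\}|,\\
\eta(s)=s\log(e+1/s)\quad(N=3),\qquad \eta(s)=s^{1/(N-2)}\quad(N\ge4),\qquad \omega(s)=s\eta(s).
\end{gather*}
Let $P_d$ be the total $\phi$-perimeter of $d$ Wulff shapes, each of volume $m/d$.

\begin{theorem}[Quantitative Alexandrov Theorem]\label{qat}
Given $N\ge3$, $\phi\in\mathcal M^{2,1}(\R^N)$ and $m,M>0$, there are $\delta_0,C>0$ with the following property. Let $E$ be admissible, with $|E|=m$, $P_\phi(E)\le M$ and $\delta=\delta(E)\le\delta_0$. Then there are $d\le C$ Wulff shapes $W(x_i,r)$ of volume $m/d$ such that:
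\begin{enumerate}
\item $|E\Delta\bigcup_iW(x_i,r)|\le C\delta$ and $-C\delta\le P_\phi(E)-P_d\le C\omega(\delta)$.
\item If $\phic(x_i-x_j)\ge(2+\gamma)r$ for all $i\ne j$ and some $\gamma>0$, then
\[P_\phi(E)-P_d\le C_\gamma\big(\delta^2+\|\kappa^\phi_E-\lambda_E\|^2_{L^2(\partial E)}\big).\]
\end{enumerate}
\end{theorem}

For $N=3$ and small $\eps=\|\kappa^\phi_E-\lambda_E\|_{L^2}$, formula \eqref{normal} below gives $\delta\le C\eps$. Hence $P_\phi(E)-P_d\le C\eps^2\log(1/\eps)$. By comparison, the isotropic inequality of \cite{JMOS} has no logarithm but requires the perimeter to stay below that of two balls. Figalli and Zhang \cite{FZ} prove sharp stability near a single ball in all dimensions, and Santilli \cite{Sa} proves qualitative anisotropic bubbling.

For $N\ge4$ the second term of $\delta(E)$ is not controlled by $\eps$ through \eqref{normal}. We control it with the flow instead: where the curvature is negative the boundary moves outward, and this increases the bounded quantity $\int_E\dist(y,\partial E)\,dy$.

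Several ideas are borrowed. The normal map is used as by Montiel and Ros \cite{MR}, and inner parallel sets as in \cite{JN1}. Lemma~\ref{mult} is a quantitative form of Allard's strong constancy lemma \cite{Al}. We use the anisotropic Michael--Simon inequality of the recent preprints \cite{FT,DGPR}, which is classical in the isotropic case. Section~\ref{sopt} uses the rotationally symmetric techniques of \cite{AAG}. Its shooting argument is in the spirit of Chen and Sun \cite{CS}, who constructed unforced flows converging to a double plane.

\subsection{The Flat Flow}\label{ssflat}
We use the scheme of \cite{MSS,KK}. Let $m=|E_0|$, let $h>0$, and let $\sd^\psi_F$ be the signed $\psi$-distance, negative in $F$. For $k\ge1$, let $E_k$ minimize
\[
E\mapsto P_\phi(E)+\frac1h\int_E\sd^\psi_{E_{k-1}}dx+\frac1{\sqrt h}\big||E|-m\big|.
\]
A \emph{flat $(\phi,\psi)$-flow} is a family $E(t)$ such that $E_{\lfloor t/h\rfloor}\to E(t)$ in $L^1$ for every $t$, along some sequence $h\to0$. Existence in all dimensions is proved in \cite{KK}. We identify $E(t)$ with its set of points of density one.

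\subsection{Outline of the Paper}
Section 2 fixes notation. Section 3 proves Theorem~\ref{qat}. Section 4 contains estimates for the scheme, Section 5 proves Theorem~\ref{main}, and Section 6 proves Theorem~\ref{sharp}.

\section{Preliminaries}

\subsection{Notations}
We write $n=N-1\ge2$, $W=W(0,1)$, $P=P_\phi$, $\kappa=\kappa^\phi$ and $dP=\phi(\nu)\,d\cH^n$. The Cahn--Hoffman vector is $\xi=\nabla\phi(\nu)$. Recall that $P(W)=N|W|$ and that $\kappa=n$ on $\partial W$. Distances are measured in $\phic$, and $d_U(y)=\dist(y,U^c)$. Surface integrals are taken against $\cH^n$ unless another measure is shown. We write $a\simeq b$ if $a/C\le b\le Ca$.

\subsection{Anisotropic perimeter and mean curvature}
For a vector field $X$ and a unit normal $\nu$, put $\dv_\phi X=\phi(\nu)\dv X-\nu\cdot(DX\,\xi)$.

\begin{definition}\label{adm}
A bounded open set $E$ of finite perimeter is \emph{admissible} if the following hold.
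\begin{itemize}
\item Outside a closed $\cH^n$-null set, $\partial E$ is a $C^2$ hypersurface with $E$ on one side.
\item No singular point lies on the boundary of a ball contained in $E$ or in $E^c$.
\item $\kappa\in L^2(\partial E)$, and $\int_{\partial E}\dv_\phi X=\int_{\partial E}\kappa\,X\cdot\nu$ for all $X\in C^1$.
\end{itemize}
\end{definition}

Let $U=E$ or $U=\R^N\setminus\overline E$, oriented by its outer normal. At regular points put $\tau(x)=\sup\{s:W(x-s\xi,s)\subset U\}$. Almost every $y\in U$ can be written uniquely as $y=x-s\xi(x)$ with $x=\pi(y)$ and $s=d_U(y)<\tau(x)$. The eigenvalues $\kappa_j$ of the tangential derivative of $\xi$ are at most $1/\tau$. The area formula and the AM--GM inequality give
\begin{equation}\label{normal}
dy=\prod_{j=1}^n(1-s\kappa_j)\,ds\,dP(x),\qquad 0\le\prod_{j=1}^n(1-s\kappa_j)\le(1-s\kappa/n)^n .
\end{equation}

\begin{theorem}[Michael--Simon inequality {\cite[Theorem 1.1]{FT}, \cite[Theorem 1.6]{DGPR}}]\label{ms}
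Let $S\subset\R^N$ be $n$-rectifiable with finite measure. If $|\int_S\dv_\phi X|\le\Lambda\|X\|_\infty$ for all $X\in C^1_c$, then $\cH^n(S)^{(n-1)/n}\le C(\phi)\Lambda$.
\end{theorem}

\subsection{Polar coordinates}
Given a center $x_0$, write $x=x_0+r\theta$ with $\theta\in\partial W$, and put $p=\nabla\phic(\theta)$. Then $\phi(p)=p\cdot\theta=1$, $\nabla\phi(p)=\theta$ and $dx=r^n\,dr\,dP(\theta)$. For a unit normal $\nu$ at $x$, set
\[
\alpha=\nu\cdot\theta,\qquad q=\phi(\nu)-\alpha\,\xi\cdot p .
\]
By ellipticity and evenness of $\phi$, we have $q\simeq\phi(\nu)-|\alpha|\simeq\dist(\nu,\R p)^2$. In particular the tangential gradient of $r$ satisfies $|\nabla_\top r|^2\le Cq$. Direct computation and the area formula give
\begin{gather}
\dv_\phi(g(r)\theta)=\frac{ng}{r}\phi(\nu)+\Big(g'-\frac gr\Big)q,\label{radial}\\
\int_S\zeta\,|\alpha|r^{-n}=\int_{\partial W}\ \sum_{r:\,x_0+r\theta\in S}\zeta\ dP(\theta).\label{area}
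\end{gather}
A subscript $i$ on $r,\theta,\alpha,q$ refers to the center $x_i$.

Functions on $\partial W$ are extended $0$-homogeneously. We use Hilbert's theorem \cite[Theorem 5.3]{KoM} on the form
\[
Q(u,\zeta)=\int_{\partial W}\big(D^2\phi(p)\nabla u\cdot\nabla\zeta-nu\zeta\big)dP .
\]
Its spectrum in $L^2(dP)$ is discrete. The eigenvalue $-n$ belongs to the constants, the kernel is spanned by the components of $p$, and all other eigenvalues are positive.

\section{Quantitative Alexandrov Theorem}

Let $E$ be as in Theorem~\ref{qat}. We let $\delta$ denote any small positive upper bound for $\delta(E)$, we write $\eta=\eta(\delta)$, and $o(1)$ refers to $\delta\to0$. After a dilation by a factor $\simeq1$ we have $\lambda_E=n$, that is, $P(E)=N|E|$. Put $f=\kappa-n$ and $J(F)=P(F)-n|F|$. Then $J(W)=|W|$ and $J(E)=|E|$, and
\begin{equation}\label{JP}
P(E)-P_d=N|E|^{n/N}\big(J(E)^{1/N}-(d|W|)^{1/N}\big).
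\end{equation}
So we need upper bounds for $J(E)-d|W|$. We first find graphs over Wulff shapes that agree with $\partial E$ up to area $C\delta$. We then show that the exceptional part changes the energy by only $C\delta\eta$.

\begin{lemma}\label{hk}
For $0<\rho<1$, the set $\{\tau\le1-\rho\}\subset\partial E$ has area at most $C\delta\rho^{-N}$, and its preimage under $\pi$ has volume at most $C\delta\rho^{-N}$. For $a\ge0$,
\begin{equation}\label{par}
\big||\{d_E>a\}|-(1-a)_+^N|E|\big|\le C\delta .
\end{equation}
There are points $z_1,\dots,z_d$, with $d\le C$ and $\phic(z_i-z_j)\ge2-o(1)$, such that $W(z_i,1-o(1))\subset E$ and $|E\Delta\bigcup_iW(z_i,1)|=o(1)$.
\end{lemma}

\begin{proof}
We have $\tau\le C$. Where $\kappa\ge0$, the Jacobian in \eqref{normal} is at most $(1-s)_+^n+C|f|$. The points $y$ with $\kappa(\pi(y))<0$ have volume at most $\delta$. Hence, for every set $S\subset\partial E$ and every interval $I$,
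\begin{equation}\label{hk1}
|\{y:\pi(y)\in S,\ d_E(y)\in I\}|\le\int_S\int_{I\cap(0,\tau)}(1-s)_+^n\,ds\,dP+C\delta .
\end{equation}
Taking $S=\partial E$ and $I=\R$, and using $P(E)=N|E|$, we get $\int(1-\tau)_+^NdP\le C\delta$. This gives the area bound, and \eqref{hk1} then gives the volume bound. The choices $I=(0,a]$ and $I=(a,\infty)$ give \eqref{par}.

Let $\rho=\delta^{1/(2N)}$, $s=\sqrt\rho$ and $A=\{d_E\ge1-\rho\}$. Let $\{z_i\}_{i\le d}$ be a maximal $2s$-separated subset of $A$. The disjoint shapes $W(z_i,s)$ lie in $\{d_E>1-\rho-s\}$, so \eqref{par} yields $d|W|\le|E|+o(1)$. Outside a set of volume $o(1)$, every $y\in E$ satisfies $d_E(y)\le1-\rho<\tau(\pi(y))$, and so lies within distance $1-\rho$ of $A$. Thus $|E\setminus\bigcup_iW(z_i,1+2s)|=o(1)$. Since $W(z_i,1-\rho)\subset E$, these shapes overlap only in volume $o(1)$, and the remaining claims follow.
\end{proof}

\begin{lemma}\label{sheets}
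There are open sets $O_1,\dots,O_d\subset E$ with boundaries $\Gamma_i=\{x_i+(1+u_i(\theta))\theta:\theta\in\partial W\}$ such that the following hold.
\begin{enumerate}
\item $D^2u_i\ge-C$, $\|u_i\|_{C^{0,1}}=o(1)$ and $\int u_i\,p\,dP=0$.
\item There are disjoint sets $\cG_i\subset\Gamma_i\cap\partial E$, on which the outer normals agree, with
\[\cH^n\Big(\partial E\setminus\bigcup_i\cG_i\Big)+\sum_i\cH^n(\Gamma_i\setminus\cG_i)\le C\delta.\]
Moreover, $g=\sum_i1_{O_i}-1_E$ satisfies $|Dg|(\R^N)+\|g\|_{L^1}\le C\delta$.
\item $|\int_{\Gamma_i}(\dv_\phi X-nX\cdot\nu)|\le C\delta\|X\|_\infty$ for $X\in C^1$. The derivative of $J(O_i)$ along $u_i+t\zeta$ is at most $C\delta\|\zeta\|_\infty$ in absolute value, for every Lipschitz $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $A=\{d_E\ge\frac12\}$. A Wulff shape covered by finitely many closed Wulff shapes with disjoint interiors lies in one of them. By compactness and Lemma~\ref{hk}, $A$ therefore splits into pieces $A_i$ with
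\[W(z_i,\tfrac12-o(1))\subset A_i\subset W(z_i,\tfrac12+o(1)).\]
Put $O_i=A_i+\frac12W\subset E$. With respect to any center $o(1)$-close to $z_i$, the set $O_i$ is star-shaped. Its radial function $1+u_i$ is locally a supremum of radial functions of shapes $W(y,\frac12)$, and these have bounded $C^2$ norm. So $u_i$ is semiconvex and $\|u_i\|_\infty=o(1)$. Semiconvexity gives
\begin{equation}\label{semi}
\|\nabla u_i\|_\infty^2\le C\|u_i\|_\infty .
\end{equation}
As a function of the center, $\int u_i\,p\,dP$ is uniformly $o(1)$-close to the same quantity for $W(z_i,1)$. The latter has a nondegenerate zero at $z_i$. A degree argument provides $x_i$.

(2) Let $\cG_i$ be the set of regular $x\in\partial E$ with $\tau(x)>\frac12$ and $x-\xi/2\in A_i$. Then $\cG_i\subset\Gamma_i$. By Lemma~\ref{hk}, $\cG=\bigcup_i\cG_i$ misses area at most $C\delta$ of $\partial E$.

Let $x\in\Gamma_i\setminus\cG_i$ be a point of differentiability, and let $c\in A_i$ be its nearest point in $A_i$. Consider the points $y\in[x,c]$ at distance $s\in(\frac18,\frac14)$ from $x$. By strict convexity, $c$ is the only nearest point to $y$ in $A$. Suppose that $x'=\pi(y)\in\cG$. Then $x'-\xi(x')/2\in A$ is at distance $\frac12-d_E(y)\le\dist(y,A)$ from $y$. So this point is $c$, and $x'=x$, a contradiction. By Lemma~\ref{hk}, the points $y$ therefore fill a set of volume at most $C\delta$.

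At each such $y$, the function $\dist(\cdot,A_i)$ is touched from above by $\phic(\cdot-c)$ and from below by $\frac12-\phic(x-\cdot)$. Both have bounded Hessian near $y$. Hence the gradient of $\dist(\cdot,A_i)$ is Lipschitz on this set, and so is the map $y\mapsto(x,s)$. This gives $\cH^n(\Gamma_i\setminus\cG_i)\le C\delta$. The bound for $Dg$ follows. The bound for $g$ then follows from the Sobolev inequality, since $g$ is integer-valued.

(3) Mollify $u_i$, keeping the lower bound on the Hessian. The curvatures $\kappa^\sigma$ of the resulting sets $O_i^\sigma$ are bounded above. By Alexandrov's theorem they converge almost everywhere, and the limit equals $\kappa_E$ almost everywhere on $\cG_i$. So $\limsup_{\sigma\to0}\int(\kappa^\sigma-n)_+\le C\delta$. On the other hand, (2) gives
\[
\sum_i\int_{\partial O_i^\sigma}(\kappa^\sigma-n)(x-x_i)\cdot\nu\ \longrightarrow\ n\sum_i\big(P(O_i)-N|O_i|\big)\ge-C\delta .
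\]
Since $(x-x_i)\cdot\nu\simeq1$, we obtain $\limsup_{\sigma\to0}\int|\kappa^\sigma-n|\le C\delta$. Both assertions follow in the limit.
\end{proof}

\begin{lemma}\label{graphs}
We have $\|u_i\|_{L^1}\le C\delta$ and $\|u_i\|_\infty+\|\nabla u_i\|_\infty^2\le C\eta$. Furthermore,
\[
J(O_i)\le|W|+C\delta\eta,\qquad \phic(x_i-x_j)\ge2-C\eta\ \ (i\ne j),\qquad |E|\ge\sum_i|O_i|-C\delta\eta .
\]
\end{lemma}

\begin{proof}
Write $u=u_i$ and $b=\|u\|_\infty$. In polar coordinates,
\[
J(O_i)=\int_{\partial W}\Big[(1+u)^n\phi\Big(p-\frac{\nabla u}{1+u}\Big)-\frac nN(1+u)^N\Big]dP .
\]
Since $\theta\cdot\nabla u=0$, Taylor expansion and Lemma~\ref{sheets}(3) give $J(O_i)\le|W|+C\|u\|_{H^1}^2$ and
\begin{equation}\label{lin}
|Q(u,\zeta)|\le C\delta\|\zeta\|_\infty+C\int(u^2+|\nabla u|^2)(|\zeta|+|\nabla\zeta|).
\end{equation}
Take $\zeta=u-2\bar u$, where $\bar u$ is the mean of $u$. Hilbert's theorem gives $Q(u,\zeta)\ge c\|u\|_{H^1}^2$, so $\|u\|_{H^1}^2\le C\delta b$.

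Next let $\zeta$ solve the linear equation associated with $Q$ whose right-hand side is $\sgn u$ minus its projection onto the kernel. The coefficients are Lipschitz, so $\|\zeta\|_{C^1}\le C$. Then \eqref{lin} gives $\|u\|_{L^1}\le C\delta$.

By \eqref{semi}, $|u|\ge b/2$ on a ball of radius $c\sqrt b$. Comparing with the capacity of that ball, we get $\|u\|_{H^1}^2\ge cb^{1+n/2}$ if $n\ge3$, and $\|u\|_{H^1}^2\ge cb^2/\log(1/b)$ if $n=2$. Since $\delta^{2/n}\le\eta$, both cases give $b\le C\eta$. This also proves the bounds for $\nabla u_i$ and $J(O_i)$.

Suppose that $\phic(x_i-x_j)=2-t$ with $t\gg\eta$. Then a part of $\Gamma_i$ of area at least $ct^{n/2}$ lies in $O_j\subset E$. By Lemma~\ref{sheets}(2) this forces $t\le C\delta^{2/n}\le C\eta$. Finally, $g_+$ is supported in the overlaps $O_i\cap O_j\subset\{|r_i-1|\le C\eta\}$. Integrating along rays gives $\int g_+\le C\eta|Dg|(\R^N)\le C\delta\eta$.
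\end{proof}

Let $V$ be the signed surface $\partial E-\sum_i\Gamma_i$, so that $\int F(x,\nu)\,dV=\int_{\partial E}F-\sum_i\int_{\Gamma_i}F$. The sets $\cG_i$ cancel, and we write $|V|$ for the area measure of what remains. By Lemma~\ref{sheets} there is a vector measure $\mathbf H$ with
\begin{equation}\label{V}
\int\dv_\phi X\,dV=\int X\cdot d\mathbf H,\qquad |V|(\R^N)+|\mathbf H|(\R^N)\le C\delta .
\end{equation}

\begin{lemma}\label{far}
For $\eta\le s\le\frac14$ we have $\int_{\{|r_i-1|<s\}}q_i\,d|V|\le Cs\delta$. For a sufficiently large constant $K$, the part of $\partial E$ outside all the layers $L_i=\{|r_i-1|<2K\eta\}$ has area at most $C\delta\eta$.
\end{lemma}

\begin{proof}
Suppose that $j\neq i$ and that $|r_i-1|,|r_j-1|\le Cs$ at some point. Then $\phic(\theta_i-\theta_j)\ge2-Cs$ there, so uniform convexity gives
\begin{equation}\label{anti}
|\theta_i+\theta_j|^2\le Cs .
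\end{equation}
With Lemma~\ref{graphs}, this shows that $q_i\le Cs$ on $\Gamma_j\cap\{|r_i-1|<2s\}$ for every $j$.

Test \eqref{V} with $g(r_i)\theta_i$, where $g$ is bounded and vanishes near $0$. We choose $g'=1/s$ for $|r-1|\le s$, $0\le g'\le1/s$ for $|r-1|\le2s$, and $|g'|\le C$ elsewhere. By \eqref{radial}, $\int_{\{|r_i-1|<2s\}}g'q_i\,dV\le C\delta$. The negative part of $V$ contributes at most $C\delta$. This proves the first claim.

Let $\chi=\min_i\min\{1,(|r_i-1|/(K\eta)-1)_+\}$. For large $K$ it vanishes on every $\Gamma_j$. Hence
\[
\int_{\partial E}|\nabla_\top\chi|^2\le\frac{C\delta}{K\eta},\qquad\int_{\partial E\cap\{\chi>0\}}|\kappa|\le C\delta ,
\]
with $C$ independent of $K$. Let $a(t)=\cH^n(\partial E\cap\{\chi>t\})$. For almost every $t$, Theorem~\ref{ms} gives
\[
a(t)^{(n-1)/n}\le C\cH^{n-1}(\partial E\cap\{\chi=t\})+C\delta .
\]
Suppose that $a(t)\ge C_1\delta^{n/(n-1)}$ for all $t<1$, with $C_1$ large. Then the last term can be absorbed, and the coarea formula gives $a^{2(n-1)/n}\le C(-a')\int_{\{\chi=t\}}|\nabla_\top\chi|\,d\cH^{n-1}$. By the Cauchy--Schwarz inequality,
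\[
1\le C\int_{\delta^{n/(n-1)}}^{C}a^{-2+2/n}\,da\ \int_{\partial E}|\nabla_\top\chi|^2\le C\,\frac\eta\delta\cdot\frac{\delta}{K\eta}.
\]
This is false for large $K$. Since $\delta^{n/(n-1)}\le\delta\eta$, the second claim follows.
\end{proof}

Small tilt does not by itself exclude extra sheets, so we also need to control multiplicity. Fix a center. Let $D\subset\partial W$ be a coordinate ball of small radius $2\ell$, let $D'$ be the concentric ball of radius $\ell$, and let $s\le\frac14$. Consider the \emph{cylinder} $Z=\{\theta\in D,\ |r-1|<2s\}$ and its ends $Z^e=Z\cap\{|r-1|\ge s\}$.

\begin{lemma}\label{mult}
Let $V$ be a finite signed sum of rectifiable sets whose first variation is a measure $\mathbf H$. Let $\mu(\theta)\ge-2$ be the number of points of $V$, counted with these signs, on the radial segment $|r-1|<s$. Put
\[
T=\int_Zq\,d|V|+|V|(Z^e),\qquad b=T+\frac{|V|(Z^e)}s+\Big|\Big(\mathbf H-\sgn(\alpha)\frac nr\,\nu V\Big)^{\!\top}\Big|(Z),
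\]
where $\top$ denotes restriction to vectors in $p^\perp$. Let $j\in\{0,1\}$. If $\int_D|\mu-j|\le c\ell^n$ for a small constant $c$, then
\[
\int_{D'}|\mu-j|\le C\big(T+b^{n/(n-1)}\big).
\]
\end{lemma}

\begin{proof}
Let $Y$ be a tangent field on $\partial W$ supported in $D$, and let $X=r^{1-n}Y(\theta)$. Then $\dv X=r^{-n}\dv_PY$, where $\dv_P$ is the divergence with respect to $dP$. Write $\nu=\alpha p+\nu'$ with $\nu'\cdot\theta=0$. For small $q$,
\[\xi=\sgn(\alpha)\big(\theta+D^2\phi(p)\nu'/\alpha\big)+O(q).\]
By homogeneity, $DX\,\theta=(1-n)X/r$. Differentiating $p\cdot X=0$ and using $D^2\phic(\theta)D^2\phi(p)\nu'=\nu'$, we get $p\cdot DX\,D^2\phi(p)\nu'=-\nu\cdot X/r$. Therefore
\[
\dv_\phi X=|\alpha|r^{-n}\dv_PY+\sgn(\alpha)\frac nr\,\nu\cdot X+O(q)(|Y|+|DY|).
\]
This is trivially true when $q$ is not small. Multiply $X$ by a radial cutoff that equals $1$ for $|r-1|\le s$ and vanishes for $|r-1|\ge2s$. By \eqref{area},
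\[
\Big|\int(\mu-j)\dv_PY\,dP\Big|\le CT\|DY\|_\infty+Cb\|Y\|_\infty .
\]
Pass to coordinates and rescale $D$ to $B_2\subset\R^n$. By Hahn--Banach, the function $w=\mu-j$ satisfies $\nabla w=\dv\mathbf T+\mathbf b$, for measures of mass $|\mathbf T|\le CT\ell^{-n}$ and $|\mathbf b|\le Cb\ell^{1-n}$. We may assume that $|\mathbf T|\le c$, since otherwise there is nothing to prove.

Let $\chi$ be a cutoff in $B_2$ equal to $1$ on $B_{7/4}$, and apply $\Delta^{-1}\dv$ to $\nabla(\chi w)$. On $B_{3/2}$ this writes $w$ as a sum of three terms:
\begin{itemize}
\item a Calder\'on--Zygmund operator applied to $\chi\mathbf T$;
\item a potential of order one of $\chi\mathbf b$;
\item a remainder bounded by $C(\|w\|_{L^1}+|\mathbf T|)\le\frac14$.
\end{itemize}
Let $\varrho_t$ be a standard mollifier. The weak-type estimates for maximal singular integrals and for Riesz potentials \cite{St} show that
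\[
\Omega=\Big\{z\in B_{5/4}:\sup_{t<1/4}|w*\varrho_t(z)|\ge\tfrac12\Big\}\quad\text{satisfies}\quad|\Omega|\le C\big(|\mathbf T|+|\mathbf b|^{n/(n-1)}\big).
\]
Since $w$ is integer-valued, $\Omega$ contains almost all of $B_1\cap\{w\ne0\}$.

Cover $B_1$ by dyadic cubes of a small fixed size. Make a Calder\'on--Zygmund decomposition of $w+3\ge0$ at a large fixed height $\Lambda$. On each selected cube $w*\varrho_t\ge1$ for some $t$ comparable to its side, so the cube lies in $\Omega$. Also $\int|w|$ over the cube is at most $C\Lambda$ times its volume. Outside these cubes $|w|\le\Lambda$. Hence $\int_{B_1}|w|\le C|\Omega|$, which rescales to the claim.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{qat}:}

\medskip
(1) Lemmas~\ref{sheets} and \ref{graphs} give $|E\Delta\bigcup_iW(x_i,1)|\le C\delta$ and $|E|=d|W|+O(\delta)$. So $r=1+O(\delta)$, and the first two inequalities follow. By \eqref{JP} and Lemma~\ref{graphs}, it remains to prove
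\begin{equation}\label{goal}
P(E)-\sum_iP(O_i)=\int\phi(\nu)\,dV\le C\delta\eta .
\end{equation}
By Lemma~\ref{far}, the part of $V$ outside $L=\bigcup_iL_i$ can be ignored.

We cover $L$ by cylinders with $\ell\simeq\sqrt\eta$ and $s\simeq\eta$. By \eqref{anti}, the doubled layer $\{|r_i-1|<4K\eta\}$ can meet $L_j$, $j\ne i$, only within distance $C\sqrt\eta$ of a point of the segment $[x_i,x_j]$. These contact regions are a fixed distance apart for different pairs.

For each such pair take one cylinder about $x_i$ with $\ell=C_1\sqrt\eta$ and $s=C_2\eta$, where $C_2\gg C_1^2\gg1$. It contains the contact region well inside, and its ends miss $L$. Let $\zeta_{ij}$ be a function of $\theta_i$ on this cylinder that equals $1$ on the ball of radius $\ell/2$, is supported in $D'$, and has gradient at most $C/\sqrt\eta$. Extend it by zero.

The function $1-\sum\zeta_{ij}$ is supported away from the contact regions. On each $L_k$ we decompose it by a partition of unity in $\theta_k$ at scale $\sqrt\eta$. The corresponding cylinders have $\ell=\sqrt\eta$ and $s=2K\eta$, and they meet no other layer.

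We have obtained a partition of unity $\{\zeta_Z\}$ on $L$, whose cylinders have bounded overlap and ends disjoint from $L$. Each $\zeta_Z$ has bounded derivative along the radial direction of its own cylinder. This uses \eqref{anti}, which gives $|\theta_j\cdot\nabla\zeta_{ij}|=|(\theta_i+\theta_j)\cdot\nabla\zeta_{ij}|\le C$.

By \eqref{V} and Lemma~\ref{far}, the measure
\[
\mathfrak m=|V|+|\mathbf H|+\eta^{-1}\Big(1_{L^c}+\sum_iq_i1_{\{|r_i-1|<2C_2\eta\}}\Big)|V|
\]
has mass at most $C\delta$. In each cylinder we have $T\le\eta\,\mathfrak m(Z)$ and $b\le C\mathfrak m(Z)$. We also have $\mu\ge-2$, because at most two of the $\Gamma_j$ meet the cylinder and each crosses a radial segment at most once. Finally, $\int_D|\mu|\le C\delta=o(\eta^{n/2})$.

Since $\delta^{1/(n-1)}\le\eta$, Lemma~\ref{mult} with $j=0$ gives $\int_{D'}|\mu|\le C\eta\,\mathfrak m(Z)$. In $Z$ we have $\phi(\nu)=|\alpha|r^{-n}+O(q+\eta)$, and $\zeta_Z$ varies by $O(\eta)$ along radial segments. So \eqref{area} yields $|\int_L\zeta_Z\,\phi(\nu)\,dV|\le C\eta\,\mathfrak m(Z)$. Summing over $Z$ proves \eqref{goal}.

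\medskip
(2) Constants may now depend on $\gamma$, and we may assume $\delta$ small in terms of $\gamma$. Let $s=\min\{\gamma,1\}/10$, $\eps=\|f\|_{L^2}$ and $u=\min\{s,\min_i|r_i-1|\}$. Let $\mu_i(\theta)$ count the points of $\partial E$ on the segment $|r_i-1|<s$. Define
\begin{align*}
U&=\int_{\partial E}u^2,& \mathcal T&=\sum_i\int_{\partial E\cap\{|r_i-1|<s\}}q_i,\\
\mathcal N&=\sum_i\int_{\partial W}|\mu_i-1|\,dP,& \mathcal B&=\sum_i\cH^n(\partial E\cap\{|r_i-1|<s,\ \alpha_i<0\}).
\end{align*}
By Lemmas~\ref{sheets} and \ref{graphs}, all four quantities are $o(1)$, and $\int_{\partial E}u\le C\delta$. The part of $\partial E$ where $u=s$ has area at most $CU$.

Test the first variation of $E$ with $g(r_i)\theta_i$, where $g=r-1$ for $|r-1|\le s$ and $g=0$ for $|r-1|\ge2s$. By \eqref{radial},
\[
\mathcal T\le C\int_{\partial E} u\,(|f|+u+q+1_{\{\alpha<0\}}),\qquad\text{so}\qquad\mathcal T\le C\big(\eps^2+U+\sqrt{U\mathcal B}\big).
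\]
Apply Lemma~\ref{mult} to $V=\partial E$ with $j=1$ and $\ell\simeq1$. We have $|\nu^\top|\le C\sqrt q$ and $|\kappa-\sgn(\alpha)n/r|\le|f|+Cu+C1_{\{\alpha<0\}}$. Hence $b=o(1)$ and $b\le C(\eps^2+U+\mathcal T+\mathcal B)$, and therefore
\[\mathcal N\le C(\mathcal T+U)+o(1)(\eps^2+\mathcal B).\]
Each radial segment starts inside $E$, so the sign of $\alpha$ alternates along it and is positive at the first crossing. Thus at most $|\mu_i-1|$ crossings have $\alpha<0$, and \eqref{area} gives $\mathcal B\le C(\mathcal N+\mathcal T)$. Combining the three estimates,
\[\mathcal T+\mathcal B+\mathcal N\le C(\eps^2+U).\]

Apply Theorem~\ref{ms} to the superlevel sets of $u^2$ and integrate over the levels. This gives
\[
\|u\|^2_{L^{2n/(n-1)}(\partial E)}\le C\int_{\partial E}(u|\nabla_\top u|+|\kappa|u^2)\le C(\eps^2+U).
\]
Interpolating with $\|u\|_{L^1(\partial E)}\le C\delta$, we obtain $U\le C(\eps^2+\delta^2)$.

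Finally, a ray with $\mu_i=1$ and crossing at $r$ lies in $E$ up to $r$. Since $r^n-\frac nNr^N\le\frac1N$, formula \eqref{area} gives
\[J(E)\le d|W|+C(\mathcal T+\mathcal N+U)\le d|W|+C(\eps^2+\delta^2).\]
Now use \eqref{JP}. \hfill$\Box$

\medskip
We record one more consequence. Integrating \eqref{par} in $a$ and undoing the dilation, we get, in the setting of Theorem~\ref{qat},
\begin{equation}\label{G}
\Big|\int_Ed_E\,dy-\frac{mr}{N+1}\Big|\le C\delta(E).
\end{equation}

\section{The Flat Flow}

In this section $h$ is small and $k\ge2$. Constants depend only on $\phi$, $\psi$ and $E_0$. Put
\[
\cP_k=P(E_k)+h^{-1/2}\big||E_k|-m\big|,\qquad h\eps_k^2=\cP_{k-1}-\cP_k,\qquad v_k=h^{-1}\sd^\psi_{E_{k-1}} .
\]

\subsection{Standard estimates}
We quote the following from \cite[Section 4]{KK}, where they are proved in every dimension; see also \cite{MSS}. The energies $\cP_k$ decrease, so $|E_k|\simeq m$. The set $E_k$ is admissible, and
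\begin{gather}
\kappa=\lambda_k-v_k\ \text{ on }\partial E_k,\qquad|\lambda_k|=h^{-1/2}\ \text{ if }|E_k|\ne m,\label{EL}\\
\int_{E_k\Delta E_{k-1}}|v_k|\,dx\le h\eps_k^2,\qquad\|v_k\|_{L^2(\partial E_k)}\le C\eps_k,\qquad|E_k\Delta E_{k-1}|\le Ch\eps_k .\label{std}
\end{gather}
The last bound is the $L^1$ estimate of \cite{KK} with $\ell=ch\eps_k$. Regularity at touching points is stated there for supporting half-spaces. Its proof is by blow-up, and it applies equally to a ball touching from either side.

\begin{lemma}\label{diam}
We have $|\lambda_k|\le C(1+\eps_k)$. If $|E_k|\ne m$, then $\cP_{k-1}-\cP_k\ge c$. Moreover,
\[
\operatorname{diam}E_k\le R_k:=C\Big(1+\sum_{j\le k}h\eps_j\Big),\qquad|\lambda_k-\lambda_{E_k}|+\|\kappa-\lambda_{E_k}\|_{L^2(\partial E_k)}\le CR_k\eps_k .
\]
\end{lemma}

\begin{proof}
Let $X=\nabla\Delta^{-1}(\varrho_s*1_{E_k})$ with a small fixed $s$. Then $\|X\|_{C^1}\le C$ and $\int_{E_k}\dv X\ge|E_k|-Cs\ge c$. Testing \eqref{EL} with $X$ gives the first claim, and the second follows from it.

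In each direction, the support function increases in one step by at most $Ch(v_k)_+$, evaluated at a contact point of $E_k$ with its convex hull. Such a point is regular, and its Gauss curvature is at most $C\kappa^n$. If $v_k>0$ there, then both $\kappa$ and $v_k$ lie in $[0,\lambda_k]$. Integrating over directions, the mean width increases by at most
\[Ch\min\{|\lambda_k|^n\eps_k,|\lambda_k|\}\le Ch\eps_k.\]
The set $E_1$ lies within $C\sqrt h$ of $E_0$ \cite{KK}, so this bounds the diameter. The last claim follows by testing \eqref{EL} with $x-x_0$, for $x_0\in E_k$.
\end{proof}

\subsection{Distance estimates}
Let either $U_k=E_k$ and $\tilde v=v_k$ for all $k$, or $U_k=\R^N\setminus\overline{E_k}$ and $\tilde v=-v_k$ for all $k$. Write $d_k=d_{U_k}$, and let $\pi$ be the projection onto $\partial U_k$.

\begin{lemma}\label{step}
\begin{enumerate}
\item If $|B|\le\Lambda$ and $d_k\le\Lambda$ on $B$, then $\int_B(d_{k-1}-d_k)_+\le C_\Lambda h\eps_k$.
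\item If $y\in U_k\cap U_{k-1}$ and $\tilde v(\pi(y))\ge a>0$, then $d_k(y)\ge d_{k-1}(y)+cah$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{std}, the set $U_{k-1}\setminus U_k$ contributes at most $Ch^2\eps_k^2\le Ch\eps_k$. For $y\in U_k$ we have $d_{k-1}(y)\le d_k(y)+Ch\,\tilde v_-(\pi(y))$. Where $\tilde v<0$, the curvature of $U_k$ is at least $-|\lambda_k|$.

If $\eps_k\le1$, the Jacobian in \eqref{normal} is therefore bounded at these points, and \eqref{std} gives the claim. If $\eps_k>1$, the same argument applies where the curvature is nonnegative. At the remaining points $\tilde v_-\le|\lambda_k|\le C\eps_k$, and we use $|B|\le\Lambda$.

(2) The shape $W(\pi(y),cah)$ is disjoint from $U_{k-1}$. Follow the segment from $y$ to $\pi(y)$ until it reaches this shape.
\end{proof}

\begin{corollary}\label{shadow}
Let $G_k=\int_{E_k}d_{E_k}\,dy\le C$ and $\delta_k=\delta(E_k)$. Then
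\[h\delta_k\le C(G_k-G_{k-1})+ChR_k\eps_k .\]
\end{corollary}

\begin{proof}
Let $S=\{y\in E_k:\kappa(\pi(y))<0\}$. By Lemma~\ref{diam}, $\delta_k\le CR_k\eps_k+|S|$. By Lemma~\ref{step}(1), $G_k-G_{k-1}\ge-Ch\eps_k$. This suffices if $R_k\eps_k\ge c$. Otherwise $\lambda_k\ge c$, so $v_k\ge c$ wherever $\kappa<0$. Then Lemma~\ref{step} and \eqref{std} give
\[G_k-G_{k-1}\ge ch\big(|S|-|E_k\setminus E_{k-1}|\big)-Ch\eps_k\ge ch|S|-Ch\eps_k.\qedhere\]
\end{proof}

\section{Long-term Convergence}

\noindent\textbf{Proof of Theorem~\ref{main}:}

\medskip
After passing to a subsequence, $\cP_{\lfloor t/h\rfloor}$ converges for every $t$ to a nonincreasing function $\cP(t)$, with limit $\cP(\infty)$. Fix a large $T_0$. For $T\gg T_0$ we consider the steps from $k_0=\lfloor T_0/h\rfloor$ to $k_1=\lfloor T/h\rfloor$, and we always take $h$ small in terms of $T$. By Lemma~\ref{diam}, $|E_k|=m$ for $k_0<k\le k_1$.

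\medskip
\emph{Step 1: the limiting energy.} By Cauchy--Schwarz, $R_k\le C\sqrt T$ for $k\le k_1$. Sum Corollary~\ref{shadow} over $k_1/2<k\le k_1$ and use Cauchy--Schwarz again. Some step in this range then satisfies
\[\delta_k\le C\big(\cP(T/3)-\cP(\infty)\big)^{1/2}+C/T.\]
The right-hand side tends to $0$ as $T\to\infty$, so Theorem~\ref{qat} shows that $\cP(\infty)=P_d$ for some $d$. We decrease $\delta_0$ and increase $T_0$ so that Theorem~\ref{qat} gives this same $d$ whenever $k_0<k\le k_1$ and $\delta_k\le\delta_0$. Let $r$ be the corresponding radius, and let $G_*=mr/(N+1)$.

\medskip
\emph{Step 2: finite length.} Choose $\varsigma=\varsigma(h,T)>0$, tending to $0$ with $h$, such that $e_k:=\cP_k-P_d+\omega(\varsigma)>0$ for $k\le k_1$. Put $\sigma_k=\delta_k+\eps_k+\varsigma$. Since $e_{k-1}=e_k+h\eps_k^2$, Theorem~\ref{qat} and \eqref{G} give
\begin{equation}\label{loj}
e_{k-1}\le C_1\omega(\sigma_k),\qquad|G_k-G_*|\le C\sigma_k .
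\end{equation}
Both inequalities are trivial when $\sigma_k\ge\delta_0$. The concave function $\Theta(e)=\int_0^eds/\omega^{-1}(s/C_1)$ satisfies $\Theta(C_1\omega(\sigma))\le C\eta(\sigma)$. By \eqref{loj},
\begin{equation}\label{chain}
\Theta(e_{k-1})-\Theta(e_k)\ge h\eps_k^2/\sigma_k .
\end{equation}
In Corollary~\ref{shadow} use $CR_k\eps_k\le\frac12\sigma_k+CR_k^2\eps_k^2/\sigma_k$, and sum. For $k_0\le j<l\le k_1$ we get
\begin{equation}\label{sum}
\sum_{j<k\le l}h\sigma_k\le CR_l^2\,\Theta(e_j)+C(G_l-G_j)+CT\varsigma .
\end{equation}
By Cauchy--Schwarz, \eqref{chain} and \eqref{sum},
\[R_{k_1}-R_{k_0}=C\sum_{k_0<k\le k_1}h\eps_k\le CR_{k_1}\Theta(e_{k_0})+C,\]
with $C$ independent of $T_0$. For large $T_0$ the factor $C\Theta(e_{k_0})$ is below $\frac12$. So $R_{k_1}$ is bounded independently of $T$, and hence so is $\sum_{k_0<k\le k_1}h\sigma_k$.

\medskip
\emph{Step 3: the rate.} Choose $l\in(k_1/2,k_1]$ with $\sigma_l\le C/T$, and put $I_j=\sum_{j<k\le l}h\sigma_k$. By \eqref{loj} and \eqref{sum},
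\[I_j\le C\eta(\sigma_j)+C/T,\qquad I_{j-1}-I_j=h\sigma_j .\]
So for $x\ge C'/T$, the quantity $I_j$ falls from $2x$ to $x$ in time at most $x/\eta^{-1}(cx)+2h$. For small $x$ this is at most $C\log(1/x)$ if $N=3$, and at most $Cx^{3-N}$ if $N\ge4$. Summing over dyadic $x$,
\begin{equation}\label{I}
I_j\le C\cR(jh)+C/T .
\end{equation}
Use \eqref{std}, and let $h\to0$ and then $T\to\infty$. We obtain $|E(t)\Delta E(t')|\le C\cR(t)$ for $t'>t$. This proves \eqref{main1} for some set $E_\infty$.

The set $E_l$ is $C/T$-close in $L^1$ to a union of $d$ Wulff shapes of radius $r$. Hence $E_\infty$ is such a union, and the shapes are disjoint because $|E_\infty|=m$. By \eqref{I}, for large $t$ some step with $t/2<kh<t$ has $\sigma_k\le C\cR(t/2)/t$. So \eqref{loj} gives, after decreasing $c$,
\begin{equation}\label{energy}
P(E(t))\le\cP(t)\le P_d+C\cR(t).
\end{equation}

Suppose now that the limiting shapes have disjoint closures. If $T_0$ is large, then $E_k$ is close to $E_\infty$ in $L^1$ for $k_0<k\le k_1$. So Theorem~\ref{qat}(2) applies with a fixed $\gamma$ whenever $\delta_k$ is small. By Lemma~\ref{diam} and the bound on $R_k$, \eqref{loj} then holds with $\omega(s)=s^2$. Repeating Steps 2 and 3 with $\eta(s)=s$ gives $\cR(t)=e^{-ct}$.

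\medskip
\emph{Step 4: perimeter and uniform distance.} It suffices to treat large $t$. Let $s=C\sqrt{\cR(t)}$, and let $F$ be any set of finite perimeter with $|F\Delta E_\infty|\le s^2$.

Consider the radial segments $|r_i-r|<s$. Those that meet $W(x_j,r+s)$ for some $j\ne i$ have directions of measure at most $Cs^{n/2}\le Cs$. By Chebyshev's inequality, the same bound holds for those on which $F\Delta E_\infty$ has length at least $s/2$. Almost every other segment meets $\partial^*F$. By \eqref{area},
\begin{equation}\label{slice}
P\big(F;\{\dist(\cdot,\partial E_\infty)<s\}\big)\ge P_d-Cs .
\end{equation}
Taking $F=E(t)$ and using \eqref{energy} proves the perimeter bound in \eqref{main2}.

Now consider the steps with $t-1\le kh\le t$, for small $h$. We have $|E_k\Delta E_\infty|\le s^2$ and $\sum h\eps_k\le Cs^2$. By \eqref{energy} and \eqref{slice}, $\partial E_k$ has area at most $Cs$ outside the $s$-neighborhood of $\partial E_\infty$.

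Let $s\le\rho\le1$ and $\dist(y_0,\partial E_\infty)\ge10\rho$. Take $U_k=E_k$ if $y_0\in E_\infty$, and $U_k=\R^N\setminus\overline{E_k}$ otherwise. Put $B=W(y_0,\rho)$ and $Y_k=\int_B(4\rho-d_k)_+$. We claim that
\begin{equation}\label{Y}
Y_k-Y_{k-1}\le-\frac{ch}\rho Y_k+Ch(s+\eps_k).
\end{equation}
If $\eps_k>1$, this follows from Lemma~\ref{step}(1), since $Y_k\le C\rho$.

If $\eps_k\le1$, the curvature of $U_k$ is bounded below where $\tilde v\le1$. By \eqref{normal} and the area bound, the points $y\in B$ with $0<d_k<4\rho$ and $\tilde v(\pi(y))\le1$ have volume at most $Cs$. Also $|B\setminus(U_k\cap U_{k-1})|\le2s^2$. At all other points of $B\cap\{d_k<4\rho\}$, Lemma~\ref{step}(2) gives a gain of $ch$. Since $Y_k\le4\rho\,|B\cap\{d_k<4\rho\}|$, Lemma~\ref{step}(1) yields \eqref{Y}.

Iterating \eqref{Y} over the unit time interval, we get $Y_k\le Ce^{-c/\rho}\rho^{N+1}+Cs$ at $k=\lfloor t/h\rfloor$. If $B\not\subset U_k$, then $d_k\le2\rho$ on $B$, and so $Y_k\ge c\rho^{N+1}$. This is impossible when $\rho=Ks^{1/(N+1)}$ with $K$ large and $t$ large. So $B\subset U_k$, and letting $h\to0$ proves \eqref{main2}. \hfill$\Box$

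\section{Optimality of the Rates}\label{sopt}

In this section $\phi=\psi=|\cdot|$. A smooth set has a unique classical evolution $V=\lambda-H$, where $H=\kappa$ and $\lambda$ is the mean of $H$. This evolution depends continuously on the initial set \cite{ES}. Every flat flow agrees with it for as long as it exists \cite[Corollary 1.2]{JN2}. It is therefore enough to construct a classical solution.

\subsection{Dumbbells}
Write $x=(x',z)$ and $\rho=|x'|$. Let $B$ and $B'$ be the unit balls of $\R^N$ and $\R^n$. We consider smooth sets $E$ of volume $2|B|$ that are invariant under rotations about the $z$-axis and under $z\mapsto-z$.

The upper half $\Sigma$ of $\partial E$ is generated by a unit-speed curve with $(\rho',z')=(\cos\vartheta,\sin\vartheta)$. The curve runs from the \emph{neck} $(a,0)$, where $\vartheta=\pi/2$, to the axis. The principal curvatures are $k_1=\vartheta'$ and $k_2=\sin\vartheta/\rho$, and $H=k_1+(n-1)k_2$.

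Let $E^+=E\cap\{z>0\}$, and let $1+g$ be the height of its barycenter. Put
\[
e=\cH^n(\Sigma)-P(B),\qquad\cE=P(E^+)-P(B)=e+|B'|a^n\ge0,\qquad\eps=\|H-\lambda\|_{L^2(\Sigma)} .
\]
Fix a small $\sigma>0$. We call $E$ a \emph{dumbbell} if the following hold.
\begin{enumerate}
\item[(a)] The radius $\rho$ first increases from $a$ to $R$ along the \emph{lower sheet} $z=w(\rho)$, and then decreases to $0$ along the \emph{top}. It has no other critical points, and $\vartheta=\pi/2$ at $\rho=R$.
\item[(b)] $k_1\le k_2$.
\item[(c)] The top has slope at most $1$ over $\rho\le\frac12$.
\item[(d)] $\cE<\sigma$ and $|g|<\sigma$.
\end{enumerate}
We have $k_2'=(k_1-k_2)\rho'/\rho$. So on each of the two pieces $k_2$ is a nonincreasing function of $\rho$, and $\beta:=\sin\vartheta-\rho/R\ge0$.

Let $Z=(x'/R,\pm\sqrt{1-\rho^2/R^2})$, with the plus sign above the plane of the equator $\rho=R$ and the minus sign below it. Its divergence is $n/R$, plus a jump of total mass $R^n|B|$ on the equatorial disc. Hence
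\begin{equation}\label{cal}
\cE=\frac12\int_{\partial E^+}|\nu-Z|^2+|B|\Big(R^n+\frac nR-N\Big).
\end{equation}
It follows that $|R-1|\le C\sqrt\cE$ and $\int_\Sigma\beta^2\le C\cE$. The flat disc in $\partial E^+$ gives $a^{n+2}\le C\cE$. By monotonicity of $k_2$, we have $\beta\le C(\rho)\sqrt\cE$ for $\rho\ge2a$.

By (c) and (d), dumbbells lie in a fixed ball. Integration by parts gives
\[\int_\Sigma H=C_n\int\rho^{n-2}\big[\sin\vartheta-(\vartheta-\tfrac\pi2)\cos\vartheta\big]ds,\]
so $c\le\lambda\le C$.

Let $w_*=R-\sqrt{R^2-\rho^2}$. On the lower sheet, for $\rho\le\frac23$, we have $d(w-w_*)\simeq\beta\,ds$ and $|\nu-Z|\simeq\beta$. The quantitative isoperimetric inequality \cite{FMP} says that $E^+$ is $C\sqrt\cE$-close in $L^1$ to a unit ball. We may center this ball at the barycenter. Since $w-w_*$ is monotone,
\begin{equation}\label{height}
|w(\rho)-w_*(\rho)-g|\le C(\rho)\sqrt\cE\qquad\text{for }4a\le\rho\le\tfrac13 .
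\end{equation}
For small $y>0$, let $\cc(y)=y^n$ if $n\ge3$, and $\cc(y)=y^2/\log(1/y)$ if $n=2$. In both cases $\cc(y)=o(y^2)$.

\begin{lemma}\label{static}
A dumbbell satisfies $a^{n-1}\le C\eps$ and $e\le C\omega(\eps)$. If $g>0$, then also $e\le C\eps^2+C\cc(g)$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. The function $\Phi=\rho^{n-1}\sin\vartheta-\lambda\rho^n/n$ satisfies $\Phi'=(H-\lambda)\rho^{n-1}\rho'$ and vanishes at the pole. So $|\Phi|\le C\eps$. At the neck this gives $a^{n-1}\le C\eps$, and at the equator it gives $|\lambda-n/R|\le C\eps$. It also follows that
\begin{equation}\label{beta}
|\beta-\Phi_0\rho^{1-n}|\le C\eps\rho^{1-n/2},
\end{equation}
where $\Phi_0=0$ on the top and $\Phi_0=a^{n-1}-\lambda a^n/n$ on the lower sheet.

Since $0\le k_2\le1/\tau$, the Jacobian in \eqref{normal} is at most $C(1+|H|)$. Since $\lambda\ge c$, this gives $\delta(E)\le C\eps$. Theorem~\ref{qat} then gives $e\le C\omega(\eps)$.

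For the last claim, solve $\vartheta'=H-(n-1)\sin\vartheta/\rho$ starting from the equator. By Gronwall's inequality, as long as $\rho\ge\frac13$, the angle and the position differ from those of the circle of radius $R$ by at most $C\eps|s|^{1/2}$ and $C\eps|s|^{3/2}$, respectively. So $|\nu-Z|\le C\eps$ there.

Comparing the volume $|B'|\int\rho^n\,dz$ with that of the ball of radius $R$, we get $|R-1|\le C(\eps+a^{n+2}+\int_{\Sigma\cap\{\rho\le1/3\}}\beta)$. Hence \eqref{cal} gives
\[\cE\le C\Big(\eps^2+a^n+\int_{\Sigma\cap\{\rho\le1/3\}}\beta^2\Big).\]
On the top, and wherever $\beta<\frac14$, we have $ds\le C|d\rho|$. By \eqref{beta}, these parts contribute at most $C\eps^2+C\omega(a^{n-1})$.

Put $y=g+\sqrt\cE+\eps$. By \eqref{height}, the lower sheet satisfies $\int_{\rho\le1/3}\beta\,ds\le C(y+a^2)$. Where $\beta\ge\frac14$, \eqref{beta} forces $\rho^{n-1}\le C(a^{n-1}+\eps^2)$. So the remaining part contributes at most $C(a^{n-1}+\eps^2)(y+a^2)$.

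If $n=2$, integrating \eqref{beta} gives $a\log(1/a)\le Cy$. If $n\ge3$, either $a^{n-2}\le C\eps^2$, or $\beta\ge c$ on $[a,2a]$ and then $a\le Cy$. In all cases $\cE\le C\eps^2+C\cc(y)$. Since $\cc(y)=o(y^2)$, the terms involving $\cE$ and $\eps$ in $\cc(y)$ can be absorbed. Finally, $e\le\cE$.
\end{proof}

\subsection{Evolution of dumbbells}
Consider the classical flow of a dumbbell whose top is spherical. We have $\dot e=-\eps^2$ and $|\dot g|\le C\eps$. Conditions (a)--(c) persist as long as (d) does, for the following reasons. If $\mathrm{II}$ is the second fundamental form, then
\begin{gather*}
(\partial_t-\Delta)(k_2-k_1)=\big[|\mathrm{II}|^2-\lambda(k_1+k_2)-2n(\rho'/\rho)^2\big](k_2-k_1),\\
(\partial_t-\Delta)\nu_z=|\mathrm{II}|^2\nu_z .
\end{gather*}
The first equation preserves (b). By the second equation and the Sturm theorem \cite{An1}, $\nu_z$ has at most three zeros on the full profile. These are the neck and the two equators, which gives (a). The slope of the top at $\rho=\frac12$ stays below $1$ because $\beta$ is small there. So the maximum principle preserves (c).

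Since $\sin\vartheta\ge\rho/R$, the surface is a Lipschitz graph over the axis wherever $\rho$ is bounded below. It is a Lipschitz graph over $\R^n$ near the poles. As $\lambda$ is bounded, interior parabolic estimates have three consequences.
\begin{itemize}
\item We have $k_2\le C$ on the top, at all times.
\item At a finite singular time $T$ we have $\liminf_{t\to T}a=0$.
\item The surfaces converge smoothly away from the axis as $t\to T$.
\end{itemize}
At the neck $k_1\le0$, so $\frac d{dt}a^2\ge-2(n-1)$. In particular, $a^2\le2(n-1)(T-t)$.

From now on $K$ is a large constant. We assume that initially $e\le K\cc(g)$, and that $g>0$ and $a$ are small in terms of $K$. The notation $o(1)$ refers to this smallness.

\begin{lemma}\label{trap}
As long as the flow is smooth and $e\ge0$, it consists of dumbbells with $\cE=o(1)$, $0<g=o(1)$ and $e\le K\cc(g)$. Moreover, $g$ needs time at least $cy^2/\cc(y)$ to decrease from $2y$ to $y$.
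\end{lemma}

\begin{proof}
Define $\Theta$ as in Section 5. The inequality $e\le C\omega(\eps)$ gives $\frac d{dt}\Theta(e)\le-\eps$, so $\int\eps\,dt=o(1)$. Thus $g=o(1)$, and $E(t)$ stays $o(1)$-close in $L^1$ to two tangent unit balls. Since $E(t)\supset\{\rho<a,|z|<\frac12\}$, we get $a=o(1)$ and $\cE=o(1)$. So (d) persists.

Suppose that $e=K\cc(g)>0$ at some time. Lemma~\ref{static} gives $\eps^2\ge cK\cc(g)$. Since $\cc'(g)^2=o(\cc(g))$,
\[\tfrac d{dt}\big(e-K\cc(g)\big)\le-\eps^2+CK\cc'(g)\,\eps<0.\]
So $e\le K\cc(g)$ persists while $g>0$.

If $g$ goes from $2y$ to $y$ in time $t$, then $y\le C\int\eps\le C\sqrt{tK\cc(2y)}$. This is the last claim. It also shows that $g$ stays bounded away from zero on bounded time intervals.
\end{proof}

Let $M$ be a large dimensional constant and $\ell_0$ a small one. We call a dumbbell \emph{thin} if $w(\ell)>M\ell$ for some $\ell\in(a,\ell_0)$. This is an open condition.

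\begin{lemma}\label{pinch}
\begin{enumerate}
\item If the flow is thin at time $0$, or at a time when $e\ge0$, then $e>0$ on its whole interval of existence.
\item If $e\ge0$ up to a finite singular time $T$, then the flow is thin at some time before $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The complement of $E$ contains $\{\rho>\ell,|z|<M\ell\}$. So it contains a copy of Angenent's self-shrinking torus \cite{An2} of size $\simeq\ell$, at distance at least $\ell$ from $E$. Under mean curvature flow this torus shrinks to the origin in time $C\ell^2$. Its distance from $E(t)$ decreases at rate at most $\sup\lambda$, so the two remain disjoint. Meanwhile $a\le C\ell$, so (d) persists.

Hence the flow becomes singular, with $a\to0$. We have $e\ge-|B'|a^n$, and $e$ is strictly decreasing because $\eps\ge ca^{n-1}$. So $e>0$ throughout.

(2) Suppose that the flow is never thin. In this proof, write $\tau=T-t$.

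\emph{Case 1: $a(t_j)\ge\theta\sqrt{\tau_j}$ for some $\theta>0$ and $t_j\to T$.} Let $\Psi=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}$. Huisken's monotonicity formula \cite{Hu} with forcing gives
\[
\frac d{dt}\int_{\partial E}\Psi\le-\frac12\int_{\partial E}\Big(H-\frac{x\cdot\nu}{2\tau}\Big)^2\Psi+\frac{\lambda^2}2\int_{\partial E}\Psi .
\]
So the first term on the right is integrable in time. On $[t_j,t_j+c\theta^2\tau_j]$ we have $a\simeq\sqrt\tau$. Hence we can choose times in these intervals at which the surfaces, rescaled by $\tau^{-1/2}$, satisfy $H-\frac12x\cdot\nu\to0$ in $L^2_{\rm loc}$.

A subsequence of the rescaled profiles converges in $C^1_{\rm loc}$ to a solution of the shrinker equation. The limit avoids the axis, and $\rho$ and $z$ are nondecreasing along it. Together with its mirror image it generates a complete embedded shrinker of revolution, diffeomorphic to $\R\times\mathbb S^{n-1}$. Kleene and M{\o}ller \cite[Theorem 2]{KlM} proved that a complete embedded shrinker of revolution is a hyperplane, a round sphere, a round cylinder, or a torus. So the limit is the cylinder. Then the flow is thin with $\ell=2a$, a contradiction.

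\emph{Case 2: $a/\sqrt\tau\to0$.} The limit profile satisfies $w(0^+,T)=0$, since otherwise the flow would be thin. Let $\bar k=\lim_{\rho\to0}k_2(\rho,T)\in(0,\infty]$, computed on the lower sheet. We claim that
\begin{equation}\label{gap}
\limsup_{t\to T}\lambda<n\bar k .
\end{equation}
Since $\lambda\le C$, we may assume that $\bar k\le C$. By Lemma~\ref{trap}, at time $T$ we have $g>0$ and $\cE\le K\cc(g)=o(g^2)$. At that time $\sin\vartheta\le\bar k\rho$. So the lower sheet lies below the sphere of radius $1/\bar k$ that is tangent to $\{z=0\}$ at the origin. Comparing with \eqref{height} at a small fixed $\rho$ gives $\bar k\ge1+cg$.

On the other hand, $\int_\Sigma(H-n/R)|\cos\vartheta|=-n|B'|(a^{n-1}-a^n/R)\le0$. Since $H\le nk_2$ and $1-|\cos\vartheta|\le\sin^2\vartheta$, we get
\[
\int_\Sigma\Big(H-\frac nR\Big)\le n\int_\Sigma\Big(k_2-\frac1R\Big)\sin^2\vartheta\le n\int_\Sigma k_2\,\beta\sin\vartheta .
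\]
The part $\rho\le\rho_1$ of the lower sheet contributes at most $Cw(\rho_1,t)$. Elsewhere $k_2\le C$ for $t$ near $T$, and the contribution is at most $C\sqrt\cE$. Let $t\to T$ and then $\rho_1\to0$. We obtain $\limsup\lambda\le n+o(g)$, which proves \eqref{gap}.

By \eqref{gap} and the monotonicity of $k_2$, there are constants $\Lambda_0<\Lambda<\Lambda_1$, a small $\rho_1$ and a time $t_1<T$ with the following property. For $t\ge t_1$ we have $\lambda\le\Lambda_0$, and $nk_2\ge\Lambda_1$ on the part $\rho\le\rho_1$ of the lower sheet. In particular, $w\ge\frac{\Lambda_1}{2n}(\rho^2-a^2)$ there. The function $w$ solves
\[
w_t=\frac{w_{\rho\rho}}{1+w_\rho^2}+\frac{n-1}\rho w_\rho-\lambda\sqrt{1+w_\rho^2}.
\]
On the region $\sqrt\tau/32\le\rho\le\rho_1$, consider
\[
\underline w=\frac\Lambda{2n}\rho^2+\varphi,\qquad\varphi=\mu\tau^{1/8}\Big(\rho^{1/4}-(\sqrt\tau/32)^{1/4}\Big),\qquad\mu>0.
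\]
We have $\varphi_{\rho\rho}=-\frac34\varphi_\rho/\rho$. So, for small $\rho_1$, the right-hand side of the equation evaluated at $\underline w$ is at least
\[
\Lambda-\Lambda_0-C\underline w_\rho+\frac{\varphi_\rho}{4\rho}\ge\frac{\varphi_\rho}{8\rho}=\frac\mu{32}\tau^{1/8}\rho^{-7/4}.
\]
For $\rho\ge\sqrt\tau/2$ we have $\varphi_t\le0$. For $\rho\le\sqrt\tau/2$ we have
\[\varphi_t\le\frac\mu8\tau^{-7/8}\rho^{1/4}\le\frac\mu{32}\tau^{1/8}\rho^{-7/4}.\]
Thus $\underline w$ is a subsolution.

Since $a/\sqrt\tau\to0$, we have $\underline w\le w$ on the parabolic boundary if we take $t_1$ near $T$ and then $\mu$ small. By comparison, $w(\sqrt\tau,t)\ge c\tau^{1/4}$. So the flow is thin with $\ell=\sqrt\tau$ for $t$ near $T$, a contradiction.
\end{proof}

\medskip
\noindent\textbf{Proof of Theorem~\ref{sharp}:}

\medskip
\emph{Initial data.} Fix $h_0\in(\frac12,1)$ with $\tan(\arcsin h_0)>2M$. Fix a smooth nonincreasing function $h$ with $h=h_0$ on $(0,1]$ and $h(y)=y^{1-n}$ for $y\ge2$. Let $\chi$ be a nonincreasing cutoff that equals $1$ on $[0,\frac18]$ and vanishes beyond $\frac14$. We choose $p$ and $M_1$ large, then $K$ large, and finally $b>0$ small. Let
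\[\alpha_0=b/M_1,\qquad\alpha_1=M_1\,\omega(b^{n-1})^{1/n}.\]
For $\alpha\in[\alpha_0,\alpha_1]$, take a unit hemisphere as the top, and define the lower sheet by
\[
\sin\vartheta=\rho+\chi(\rho)\big(h(\rho/b)+(\alpha/\rho)^p\big).
\]
Below $\rho=1$, the right-hand side equals $1$ at exactly one radius $a$. We have $\alpha\le a\le2\alpha$, and near $a$ we have $1-\sin\vartheta\ge c\min\{1,p(\rho-a)/a\}$, with $c$ independent of $p$. Reflect in the plane of this neck, and dilate to volume $2|B|$.

This gives a continuous family of smooth sets. They satisfy (a) and (c), and they satisfy (b) because $\sin\vartheta/\rho$ is nonincreasing. The dilation factor is $1+O(b^{n-1}+\alpha^n)$. Integrating in \eqref{cal} gives
\[
\cE\le C\omega(b^{n-1})+C\alpha^n/p ,
\]
with $C$ independent of $p$ and $M_1$ once $b$ is small. By \eqref{height}, $g\simeq\eta(b^{n-1})$, with constants independent of $b$. Since $\cc(\eta(b^{n-1}))\simeq\omega(b^{n-1})$, every member of the family is a dumbbell with $e\le K\cc(g)$.

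For $\alpha=\alpha_1$ we have $e=\cE-|B'|a^n<0$, because $p$ and $M_1$ are large. For $\alpha=\alpha_0$ the slope exceeds $2M$ on $[a,b]$, so the set is thin.

\medskip
\emph{Shooting.} Let $\mathcal A$ be the set of $\alpha$ for which the classical flow is thin at some time when $e>0$. Let $\mathcal A'$ be the set of $\alpha$ for which it reaches $e<0$. Both sets are relatively open, by continuous dependence. By Lemma~\ref{pinch}(1) they are disjoint and $\alpha_0\in\mathcal A$. Also $\alpha_1\in\mathcal A'$. So some $\alpha$ belongs to neither set.

For this $\alpha$ we have $e\ge0$ throughout, and hence $e>0$, since $e$ is strictly decreasing. The flow is never thin, so by Lemma~\ref{pinch}(2) it exists for all time.

By Theorem~\ref{main} the flow converges to a union $E_\infty$ of equal balls. By symmetry and the proof of Lemma~\ref{trap}, these are two unit balls centered on the axis. Since $0\in E(t)$ for all $t$, \eqref{main2} shows that they touch at the origin. The barycenter of $E_\infty^+$ therefore has height $1$, and so
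\[|E(t)\Delta E_\infty|\ge cg(t).\]
By Lemma~\ref{trap}, the time $g$ needs to go from $2y$ to $y$ is at least $c\log(1/y)$ if $N=3$, and at least $cy^{3-N}$ if $N\ge4$. Summing over dyadic $y$ gives $g(t)\ge ce^{-C\sqrt t}$ and $g(t)\ge c(1+t)^{-1/(N-3)}$, respectively. \hfill$\Box$

\medskip
Along this solution $\delta(E(t))\le C\eps(t)$. If $\omega$ in Theorem~\ref{qat}(1) could be replaced by a modulus that is $o(\omega)$ at the origin, then integrating $\dot e=-\eps^2$ would contradict Theorem~\ref{sharp}. So the modulus $\omega$ is optimal in every dimension $N\ge3$.

\begin{thebibliography}{DGPR}
\bibitem[Al]{Al} W.~K.~Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986).
\bibitem[AAG]{AAG} S.~Altschuler, S.~Angenent, Y.~Giga, \emph{Mean curvature flow through singularities for surfaces of rotation}, J. Geom. Anal. 5 (1995).
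\bibitem[An1]{An1} S.~Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988).
\bibitem[An2]{An2} S.~Angenent, \emph{Shrinking doughnuts}, in Nonlinear Diffusion Equations and Their Equilibrium States 3, Birkh\"auser, 1992.
\bibitem[AJJ]{AJJ} V.~Arya, S.~Jeon, V.~Julin, \emph{Eventual regularity of the volume-preserving mean curvature flow in three and two dimensions}, arXiv:2603.24091.
\bibitem[CS]{CS} J.~Chen, A.~Sun, \emph{Mean curvature flow with multiplicity 2 convergence}, preprint, 2023.
\bibitem[DGPR]{DGPR} G.~De Philippis, L.~Gennaioli, A.~Pigati, F.~Rindler, \emph{Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality}, arXiv:2609.34573.
\bibitem[ES]{ES} J.~Escher, G.~Simonett, \emph{The volume preserving mean curvature flow near spheres}, Proc. Amer. Math. Soc. 126 (1998).
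\bibitem[FZ]{FZ} A.~Figalli, Y.~R.-Y.~Zhang, \emph{Sharp stability of Alexandrov's theorem for $C^1$ domains in the small-excess regime}, arXiv:2606.13335.
\bibitem[FT]{FT} B.~Firester, R.~Tsiamis, \emph{The anisotropic Michael--Simon inequality}, arXiv:2608.31164.
\bibitem[FMP]{FMP} N.~Fusco, F.~Maggi, A.~Pratelli, \emph{The sharp quantitative isoperimetric inequality}, Ann. of Math. 168 (2008).
\bibitem[Hu]{Hu} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem[JMOS]{JMOS} V.~Julin, M.~Morini, F.~Oronzio, E.~Spadaro, \emph{A sharp quantitative Alexandrov inequality and applications to volume preserving geometric flows in 3D}, arXiv:2406.17691.
\bibitem[JMPS]{JMPS} V.~Julin, M.~Morini, M.~Ponsiglione, E.~Spadaro, \emph{The asymptotics of the area-preserving mean curvature and the Mullins--Sekerka flow in two dimensions}, arXiv:2112.13936.
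\bibitem[JN1]{JN1} V.~Julin, J.~Niinikoski, \emph{Quantitative Alexandrov theorem and asymptotic behavior of the volume preserving mean curvature flow}, arXiv:2005.13800.
\bibitem[JN2]{JN2} V.~Julin, J.~Niinikoski, \emph{Consistency of the flat flow solution to the volume preserving mean curvature flow}, arXiv:2206.05002.
\bibitem[Ki]{Ki} E.~Kim, \emph{Area-preserving crystalline curvature flow in two dimensions}, arXiv:2606.06911.
\bibitem[KK]{KK} E.~Kim, D.~Kwon, \emph{Area-preserving anisotropic mean curvature flow in two dimensions}, arXiv:2405.08296.
\bibitem[KlM]{KlM} S.~J.~Kleene, N.~M.~M{\o}ller, \emph{Self-shrinkers with a rotational symmetry}, arXiv:1008.1609.
\bibitem[KoM]{KoM} A.~V.~Kolesnikov, E.~Milman, \emph{Local $L^p$-Brunn--Minkowski inequalities for $p<1$}, arXiv:1711.01089.
\bibitem[MR]{MR} S.~Montiel, A.~Ros, \emph{Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures}, in Differential Geometry, Pitman Monogr. 52, 1991.
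\bibitem[MPS]{MPS} M.~Morini, M.~Ponsiglione, E.~Spadaro, \emph{Long time behaviour of discrete volume preserving mean curvature flows}, arXiv:2004.04799.
\bibitem[MSS]{MSS} L.~Mugnai, C.~Seis, E.~Spadaro, \emph{Global solutions to the volume-preserving mean-curvature flow}, Calc. Var. Partial Differential Equations 55 (2016).
\bibitem[Sa]{Sa} M.~Santilli, \emph{Bubbling of almost critical points of anisotropic isoperimetric problems with degenerating ellipticity}, arXiv:2603.25644.
\bibitem[St]{St} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\end{thebibliography}

\end{document}
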